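\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}

\begin{document}
\title{Holomorphic parafermions in random cluster models with $1\le q<4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Critical planar lattice models are expected to carry fields of fractional spin which become holomorphic in the scaling limit. For the random cluster model with cluster weight $q$, Smirnov \cite{Sm} proposed such a field. It is the probability that the Dobrushin interface visits a point, each visit being weighted by a phase proportional to the winding. For the Ising value $q=2$ he proved that this observable, divided by $\delta^\sigma$, converges to $(\Phi')^\sigma$. Here $\delta$ is the mesh, $\sigma=1/2$, and $\Phi$ maps the domain onto a strip. He conjectured that for every $q\in[0,4]$, with a spin $\sigma$ depending on $q$, the observable is at least approximately discrete analytic and has the same kind of limit.

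We prove both assertions for $1\le q<4$, a range which includes bond percolation and the three-state Potts model. As in \cite{Sm}, the domains need only converge in the Carath\'eodory sense, and the normalization is the pure power $\delta^\sigma$. The limit is $(\Phi')^\sigma$ times a positive constant.

The Ising theorem has been carried over to isoradial graphs \cite{CS}, to s-embeddings \cite{Ch} and to the near-critical regime \cite{Pa}, always at $q=2$. For other $q$ the observable satisfies only half of the discrete Cauchy--Riemann equations \cite{Sm06,RC}. This half led to crossing estimates \cite{DST,DMT}, but not to a limit. Very recently the convergence of the interface to $\mathrm{SLE}_\kappa$ in Jordan domains was established in the preprints \cite{OA1,OA2}, for $q<4$ by means of a different observable with four boundary changes. See also \cite{ADHLM} for $q=4$, and \cite{Zh} for an earlier claim at $q=1$, which we do not use. We take \cite{OA1} as an input. We know of no earlier proof of Smirnov's conjecture for any $q\in[1,4)$ other than $2$.

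Two obstacles separate the convergence of curves from that of the observable. First, the interface visits a point with probability about $\delta^{1-\kappa/8}$, which is much larger than $\delta^\sigma$. So the observable is the small remainder of an oscillating sum. Second, a limit theorem without a rate detects a power law only up to a slowly varying factor.

We deal with the first obstacle by a blow-up argument, in the manner of compactness proofs in elliptic regularity \cite{AL}. It was known that $(\Phi')^\sigma$ is an SLE martingale \cite{Sm06,RC}. We show that it is the only one with the growth, continuity and symmetry that a blow-up limit must have. The defect in the missing Cauchy--Riemann equation has the wrong symmetry under a quarter turn, so the same argument makes it smaller than the observable by a power of $\delta$. Summing the exact half of the equations against $z^{\sigma-1}$ then gives an almost conserved quantity, and this removes the second obstacle. Boundary sums of this kind go back to \cite{DS}.

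Section~\ref{sec:results} states the results and the inputs. Section~\ref{sec:move} estimates the effect of moving the boundary, and Section~\ref{sec:liou} classifies the martingales. In Section~\ref{sec:limit} we pass to the limit for a class of domains containing the Jordan ones, and in Section~\ref{sec:rough} for all domains. Two arm estimates are proved in Appendix~\ref{sec:apriori}.

\section{Statement of results}\label{sec:results}

Fix $1\le q<4$ and put
$$\sigma=1-\tfrac2\pi\arccos\tfrac{\sqrt q}2\in[\tfrac13,1),\qquad \kappa=\tfrac8{1+\sigma}\in(4,6],\qquad \lambda=1-\tfrac\kappa8 .$$
Then $\sigma-\lambda=\sigma\lambda=\kappa\sigma^2/8$. Constants, including those implied by $\lesssim$, may depend on $q$.

Divide the plane into square \emph{tiles} of side $\delta$, and color their corners primal and dual in a chessboard fashion. The centers of the tiles are the medial vertices. The midpoints of their sides, which we call \emph{ports}, are the centers of the medial edges. In each tile either the primal or the dual diagonal is open, and two arcs join the ports without crossing it.

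A \emph{Dobrushin domain} $D$ is a bounded simply connected domain, possibly with slits. Its boundary, read counterclockwise, consists of a tile side $a$, a path of dual edges (the \emph{free arc}), a tile side $b$, and a path of primal edges (the \emph{wired arc}). The boundary edges are open, and a configuration has weight $\sqrt q^{\,\#\text{loops}}$. This is the critical random cluster measure $\phi_D$ with Dobrushin boundary conditions. Besides loops there is an interface $\gamma$ from $a$ to $b$.

Let $\Phi$ map $D$ onto the strip $\mathbb R\times(0,2)$, sending $a,b$ to $\mp\infty$, and fix a branch of $\arg\Phi'$. Let $W$ be the continuous argument of the tangent to $\gamma$ which equals $-\arg\Phi'$ at $b$. For a port $e$ and a tile center $z$ set
\begin{gather*}
F(e)=\EE\big[\mathbf 1_{e\in\gamma}\,e^{-i\sigma W(e)}\big],\qquad F(z)=F_h(z)+F_v(z),\\
F_h(z)=\tfrac12\big(F(z+\tfrac\delta2)+F(z-\tfrac\delta2)\big),\qquad
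F_v(z)=\tfrac12\big(F(z+\tfrac{i\delta}2)+F(z-\tfrac{i\delta}2)\big).
\end{gather*}
For $q=2$ this $F(z)$ is the vertex observable of \cite{Sm}. The ratio $F/(\Phi')^\sigma$ does not depend on the branch. It is unchanged by reversing $\gamma$, and by translations and rotations of the tiling. Symmetries which exchange the colors are always combined with a reversal.

The known half of the Cauchy--Riemann equations \cite{Sm06,RC} is
\begin{equation}\label{eq:cr}
F(z+\tfrac\delta2)-F(z-\tfrac\delta2)+i\big(F(z+\tfrac{i\delta}2)-F(z-\tfrac{i\delta}2)\big)=0 .
\end{equation}
The other half would be $F_h=F_v$, which is true for $q=2$. We show that it always holds approximately.

\begin{prop}\label{prop:main}
There is $\eps>0$ such that in every Dobrushin domain, with $d=\mathrm{dist}(z,\partial D)$,
$$|F(z)|\lesssim(\delta/d)^{\sigma},\qquad |F_h(z)-F_v(z)|\lesssim(\delta/d)^{\sigma+\eps}.$$
\end{prop}

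\begin{thm}\label{thm:main}
For every $q\in[1,4)$ there is $c_q>0$ with the following property. Let Dobrushin domains $D_k$ of mesh $\delta_k\to0$ converge to $(\Om,a,b)$, $a\ne b$, in the Carath\'eodory sense, with convergent branches of $\arg\Phi_k'$. Then, uniformly on compact subsets of $\Om$,
$$\delta_k^{-\sigma}F_k\rightrightarrows c_q\,(\Phi')^\sigma .$$
\end{thm}

\begin{rem}
This falls short of \cite[Conjecture 2.4]{Sm} in two ways. We do not treat $q<1$, where the FKG inequality fails, or $q=4$, where Theorem~B below fails and $\sigma=1$. We also do not compute $c_q$; by \cite{Sm}, $c_2=1$.
\end{rem}

A \emph{marked domain} $\Om\ni0$ is described by a conformal map $\psi:\DD\to\Om$ and numbers $\theta\in(0,2\pi)$, $\Theta\in\mathbb R$, with
$$\psi(0)=0,\quad \psi'(0)=re^{i\Theta},\quad a=\psi(e^{-i\theta/2}),\quad b=\psi(e^{i\theta/2}).$$
The number $\Theta$ fixes the branch by $\arg\Phi'(0)=-\Theta-\pi/2$. Thus
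\begin{equation}\label{eq:phi}
\Phi'(0)^\sigma=\mathrm{const}\cdot r^{-\sigma}e^{-i\sigma\Theta}\sin^\sigma(\theta/2).
\end{equation}
Carath\'eodory convergence means convergence of $\theta$ and $\Theta$, and locally uniform convergence of $\psi$. We call $\Om$ \emph{analytic} if $\psi$ is univalent near $\overline\DD$. We write $\Om^\eta$ for the analytic domain given by $\psi((1-\eta)\,\cdot)$. A \emph{lattice approximation} of a Jordan domain is one whose marked boundary curves converge uniformly.

Besides the FKG inequality, duality and comparison of boundary conditions, we use two results, both valid for $1\le q<4$. The first is from a preprint.

\begin{thmA}[{\cite[Theorem 1.1(i)]{OA1}}]
For lattice approximations of a bounded marked Jordan domain by simple closed polygons of the primal lattice, $\gamma$ converges in law to chordal $\mathrm{SLE}_\kappa$, in the uniform metric on curves.
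\end{thmA}

\begin{thmB}[{\cite[Theorem 1.2]{DMT}}]
If the extremal distance between two opposite sides of a discrete quad is at most $L$, then an open path joins them with probability at least $c(L)>0$, whatever the boundary conditions.
\end{thmB}

We also use three standard consequences of Theorem~B.
\begin{itemize}
\item The number of clusters crossing a quad or an annulus has a geometric tail, whose ratio tends to $0$ as the region gets longer.
\item Changing the boundary conditions on a box, or on the interior sides of a half-box, changes the probabilities of events in the box of half the size by a bounded factor. We refer to this as \emph{mixing}; see \cite{DST,DM}.
\item The conformal images of interfaces are tight together with their Loewner driving functions, and the two converge jointly along subsequences \cite{KS,DST}.
\end{itemize}

\section{Moving the boundary}\label{sec:move}

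We observe the tile at the origin. Let $Y$ be one of the two random variables whose expectations define $F(0)$ and $F_h(0)-F_v(0)$, and write $f(D)=\EE Y$. Let $\La_n$ be the square of $(2n+1)^2$ tiles centered at $0$. Put
$$S(n)=\sup\big|\EE[Y\mid\text{configuration outside }\La_n]\big| ,$$
the supremum being over all Dobrushin domains containing $\La_n$ and all outside configurations. It does not increase with $n$.

In this supremum we also allow multi-sheeted domains, that is, simply connected surfaces glued from tiles without interior branch points. They are needed only in Section~\ref{sec:rough}. Identity \eqref{eq:cr} and the first two lemmas below hold for them with the same proofs.

A Dobrushin domain $D'\subset D$ is a \emph{wired cut} of $D$ if it arises by conditioning a set $K$ of edges to be open. \emph{Free cuts} are defined dually. On $D'$ we take the branch of $\arg\Phi'$ which agrees with that of $D$ on a common boundary arc. Then $W$ does not change, and by Schwarz reflection the branches are close when the domains are.

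Let $\La=\La_n$ and $\La'=\La_{Mn}\subset D$, where $M$ is a large constant. Let $k$ count the clusters that meet $\La'$ but not the wired arc. Define
$$u(D)=\log_q\phi_D\big[q^{-k}\mid\La'\text{ closed}\big]\quad(q>1),\qquad u(D)=-\phi_D[k\mid\La'\text{ closed}]\quad(q=1).$$
Define $u^*$ in the same way for the dual model, and put $U=u-u^*$. The weight $q^{-k}$ ties $\La'$ to the wired arc. So for $q>1$ and a wired cut,
\begin{equation}\label{eq:cross}
q^{\,u(D')-u(D)}=\frac{\phi_D(K\text{ open}\mid\La'\text{ tied to the wired arc})}{\phi_D(K\text{ open}\mid\La'\text{ closed})}\ge1 .
\end{equation}
For all $q$, opening edges increases both $u$ and $-u^*$, and closing edges decreases them. Duality changes the sign of $U$.

\begin{lem}\label{lem:U}
If $D'\supset\La'$ is a cut of $D$, then $|f(D')-f(D)|\lesssim S(n)\,|U(D')-U(D)|$.
\end{lem}

\begin{proof}
We may assume that the cut is wired and that $h=U(D')-U(D)\le1$. Let $\xi$ record the open connections outside $\La$ among the vertices of $\La$ and the wired arc. Let $\xi^*$ be its dual analogue. We construct a coupling in which, with probability $1-O(h)$, the configurations are ordered and have the same $\xi$ and $\xi^*$. For $q=1$ the obvious coupling will do, by the definition of $U$.

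Let $q>1$. By monotonicity, \eqref{eq:cross} bounds the ratio of the probabilities that $K$ is open under any two conditions imposed in $\La'$. By Bayes' formula the two laws in $\La'$ have density ratio $1+O(h)$. Couple them to agree with probability $1-O(h)$, and couple the exteriors monotonically.

Let $\alpha$ be the configuration in $\La'\setminus\La$, and let $J$ and $J^*$ count its primal and dual crossing clusters. Condition first on $\alpha$ and on $\La$ being closed. The number $k_1$ of clusters meeting $\La$ but not the wired arc ranges over an interval of length at most $J$. It drops whenever $\xi$ becomes coarser. Applying the bound \eqref{eq:cross} to the tying of $\La$, we see that the two expectations of $q^{-k_1}$ have ratio $1+O(h)$. Hence the two laws of $\xi$ are at total variation distance $O(q^Jh)$.

Now replace the closed configuration in $\La$ by any other. This multiplies both laws by the same function of $\xi$, which varies by a factor of at most $q^J$. So the distance is $O(q^{2J}h)$. In any monotone coupling, the probability that $\xi$ changes is at most the difference of the expectations of $k_1$, which is $O(q^{3J}h)$. Dually, $\xi^*$ changes with probability $O(q^{3J^*}h)$. For large $M$ both $q^{3J}$ and $q^{3J^*}$ have bounded expectation, and the coupling is constructed.

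The pair $(\xi,\xi^*)$ determines the conditional law in $\La$. Together with the configuration in $\La$, it also determines which ports lie on $\gamma$. If two ordered configurations both have $e\in\gamma$, their windings at $e$ agree. Indeed, take an open path from $e$ to the wired arc in the smaller one, and a dual path from $e$ to the free arc in the larger one. These form a crosscut which both interfaces cross only at $e$. Beyond it both are simple curves to $b$ in the same simply connected domain. So on the good event the two conditional expectations of $Y$ coincide, and they are always bounded by $S(n)$.
\end{proof}

Let $K\subset N\subset Q$ be sets of edges, with $Q$ disjoint from $\La'$. Let $E$ be the event that no open dual path, using no edge of the free arc, leads from $N$ out of $Q$. We use $E$ only in positions where the open paths that block the dual ones must end on the wired arc, and we call these paths a \emph{shield}. Let $\Delta$ be the increase of $U$ caused by opening $K$. Whenever we bound $\Delta$, the set $Q\setminus N$ is at least as long as a fixed quad or annulus.

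\begin{lem}\label{lem:shield}
{\rm(a)} Suppose that $E$ has probability at least $1-t\ge1/2$ under all boundary conditions on $Q$. Then $\Delta\lesssim t\log(2/t)$. Moreover, the measures before and after opening $K$ can be coupled, revealing only edges of $Q$, so that with probability at least $1-t$ they induce the same boundary conditions outside $Q$.

{\rm(b)} Let $q>1$, let $Q$ be cut off by a single crosscut, and let $\phi_Q$ have free conditions on that crosscut. Then $\Delta\lesssim\log\big(\phi_Q(E\mid K\text{ open})/\phi_Q(E)\big)$.

{\rm(c)} Let $q=1$, and let $t$ be the probability that opening $K$ changes the primal or dual connections among the two arcs and the vertices outside $Q$. Then $\Delta\lesssim t\log(2/t)$.
\end{lem}

\begin{proof}
Explore the dual clusters from the outside of $Q$. On $E$ the boundary condition behind the shield is the largest possible. So for any two boundary conditions $\zeta,\zeta'$ on $Q$, imposed on the primal or on the dual model,
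$$\phi^{\zeta'}(K\text{ open})\le\phi^{\zeta}(K\text{ open}\mid E)=\phi^\zeta(K\text{ open})\,\frac{\phi^\zeta(E\mid K\text{ open})}{\phi^\zeta(E)} .$$
With \eqref{eq:cross} and its dual this gives (b), and the bound in (a) for $q>1$. For $q=1$ the changes in $k$ and in its dual are bounded by numbers of crossing clusters, which have geometric tails. This gives (c), and hence the bound in (a). For the coupling, explore the dual clusters of $N$ in the smaller configuration of a monotone coupling.
\end{proof}

Fix $\beta\in(2\sigma\lambda,1)$, taking $\beta=1/5$ if $q=1$. This is possible because $2\sigma\lambda<1$, and $2\sigma\lambda=1/6$ for $q=1$.

A \emph{window} is a conformal map of a neighborhood of $[-2,2]\times[0,2]$ into the plane, avoiding $\La'$. We use it as a coordinate $w$, and write $N_s=[-s,s]\times[0,s]$. A sequence of domains with mesh tending to $0$ is \emph{$\eta$-flat} in the window if eventually:
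\begin{itemize}
\item it contains the part above height $\eta$;
\item the boundary path facing this part lies in $0<\mathrm{Im}\,w<\eta$, and is $\eta$-close as a curve to the bottom side;
\item this path has one color, or it changes color once, within distance $\eta$ of $0$. In the second case we also require that it converge to a horizontal line outside $N_{1/4}$.
\end{itemize}

\begin{lem}\label{lem:window}
Let $D_k'$ be a cut of $D_k$ made inside $N_{1/4}$, both sequences being $\eta$-flat. Then $\limsup|U(D'_k)-U(D_k)|\lesssim\eta^\beta$, with a constant independent of the window.
\end{lem}

\begin{proof}
By duality we may assume that the cut is wired. Let $Q$ be cut off by the crosscut $\Gamma$ along the top and the vertical sides of $R=[-1,1]\times[0,1]$.

Let $q>1$. With free conditions on $\Gamma$, the set $Q$ is a Dobrushin domain. One of its marked points, say $b_0$, lies at a bottom corner. Let $E_s$ be the shield event for $N=N_s$. It says that the interface, traced from $b_0$, reaches the bottom on the far side of $N_s$ before it enters $N_s$. Let $P(s)$ be the probability of this event for the limit curve of Theorem~A in $R$. It decreases in $s$.

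In the order of boundary conditions, $Q$ and its cut lie between lattice approximations of two Jordan domains which are rectilinear in the window and $O(\eta)$-close to $R$. Their conformal maps onto $R$, normalized by the marked points and the bottom corners, move points by $O(\eta\log(1/\eta))$. To see this, reflect in the vertical sides, apply the maximum principle to the imaginary part, and estimate its conjugate. So with $\eta'=C\eta\log(1/\eta)$, Theorem~A places all limit points of $\phi_Q(E_s)$ and $\phi_Q(E_s\mid K\text{ open})$ in $[P(s+\eta'),P(s-\eta')]$.

When the color changes, $E_s$ requires touching the free arc. In that case the free sides of the comparison domains can be taken arbitrarily close to that of $Q$ outside $N_{1/4}$. By Theorem~B, an open path which comes very close to the free arc is joined to it with probability close to $1$. So the same bounds hold.

By the pigeonhole principle some $s\in[1/3,1/2]$ has $P(s-\eta')-P(s+\eta')\lesssim\eta'$. Also $\phi_Q(E_s)\ge c$ by Theorem~B. Now apply Lemma~\ref{lem:shield}(b).

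Let $q=1$. Consider the conformal image of a half-annulus whose radii have ratio $\rho$. As the mesh tends to $0$, the probabilities of one arm and of three alternating arms across it are at most $\rho^{1/3-o(1)}$ and $\rho^{2-o(1)}$. This follows from Theorem~A as in \cite{SW}: if the inner arc is wired and the rest is free, all crossing interfaces belong to $\gamma$.

The event in Lemma~\ref{lem:shield}(c) requires a cluster that joins $\Gamma$ to $K$ but not to the wired arc. Suppose it meets $K$ at distance $d$ from the color change, with $d=1$ if there is none. Then there are three alternating arms from scale $\eta$ to scale $d$, and one arm from scale $d$ to scale $1$. Summing over boxes of size $\eta$, with $d_0=\eta^{3/4}$, we get
$$t\lesssim d_0^{1/3-o(1)}+\sum_{\text{dyadic }d\ge d_0}\frac d\eta\Big(\frac\eta d\Big)^{2-o(1)}\le\eta^{1/4-o(1)}.\qedhere$$
\end{proof}

In the rest of this section $n_k\delta_k$ converges to a small fixed multiple of $r$, so that $\La'\subset\psi(\DD/4)$. To state estimates for $U$ and $f$ together, we write
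$$\|D_k-D_k'\|=\limsup_k\Big(|U(D_k)-U(D_k')|+\frac{|f(D_k)-f(D_k')|}{S(n_k)}\Big),$$
with $0/0=0$.

\begin{lem}\label{lem:holder}
Let $\Om'\Subset\Om$ be analytic, with close branches, and let $\theta\in[\theta_0,2\pi-\theta_0]$. Suppose that $\psi^{-1}(\partial\Om')$ is $\eta$-close to the unit circle as a marked curve. Then any lattice approximations satisfy $\|D_k-D_k'\|\le C(\theta_0)\eta^\beta$.
\end{lem}

\begin{proof}
Use windows which are logarithmic coordinates on $\DD$, of a fixed small size, composed with $\psi$. Near $a$, make a wired cut and a free cut along $\partial D_k'$, and do the same near $b$. During these four cuts the boundary elsewhere in their windows is still that of $D_k$. Then remove the rest of $D_k\setminus D_k'$ by a bounded number of cuts in windows of one color. All the domains which occur are $O(\eta)$-flat. Apply Lemmas~\ref{lem:window} and~\ref{lem:U} to each cut.
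\end{proof}

Comparing each domain with $\Om^\eta$ for small $\eta$ gives a consequence that we use repeatedly. If two analytic domains are close enough to a given marked domain in the Carath\'eodory sense, then $\|D_k-D_k'\|$ is small for their approximations.

Call a sequence $D_k$ \emph{tame} if there are uniformly bounded connected sets $Z_k$, with $\partial D_k\subset Z_k\subset\mathbb C\setminus D_k$, having the following property. For every $\rho>0$, each $Z_k$ is a union of a bounded number of connected sets of diameter at most $\rho$. This holds whenever the boundary curves converge uniformly.

\begin{prop}\label{prop:tame}
Let $D_k$ be tame and converge to $\Om$, and let $D^\eta_k$ approximate $\Om^\eta$. Then $\|D_k-D_k^\eta\|\to0$ as $\eta\to0$.
\end{prop}

\begin{proof}
We pass to subsequences freely. We first show that
$$\liminf_k\big(U(D_k)-U(D_k^\eta)\big)\ge-o_\eta(1).$$
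The idea is to prune the wired boundary to a finite graph.

Take a polygonal crosscut $\ell$ of $\Om$ which runs close to the free arc and ends on the wired arc near $a$ and $b$. In $D_k$, link its ends to the nearest boundary points. These lie on the wired arc by Beurling's estimate. Closing all edges beyond $\ell$ gives a domain $D_k^\ell$ with $U(D^\ell_k)\le U(D_k)$.

Add to $Z_k$ a large circle and a segment joining it to $Z_k$. The Hausdorff limit $Z$ is a locally connected continuum, hence arcwise connected. So it contains finite connected graphs $T$, made of simple arcs, which include the circle and the ends of $\ell$ and are as dense in $Z$ as we like. Let $\Om_T$ be the component of $0$ in $\mathbb C\setminus(T\cup\ell)$, with free arc $\ell$. By the kernel theorem we can choose $\ell$ and $T$ so that $\Om_T$ is arbitrarily close to $\Om$.

Each edge of $T$ can be followed, to any given accuracy, by a finite chain of Hausdorff limits of small connected pieces of $Z_k$, in which consecutive members intersect. The pieces themselves become connected if we add finitely many discs of radius $o(1)$. Opening the edges of $D_k^\ell$ in one such disc changes $U$ by $o(1)$, by Lemma~\ref{lem:shield}(a). Indeed, Theorem~B gives a shield with positive conditional probability in each dyadic annulus around the disc. If the disc is at an end of $\ell$, the annulus is slit along $\ell$.

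A diagonal argument now gives primal lattice graphs $T_k$, converging uniformly to $T$ and contained in the complement of $D_k^\ell$ up to such discs. The domain $D_k^T$ bounded by $T_k$ and $\ell$ satisfies $U(D_k^T)\le U(D_k^\ell)+o(1)$.

Compare $D^T_k$ with an approximation of $\Om_T^{\eta'}$. Outside small discs around the vertices of $T$ and the ends of $\ell$, each side of an edge is locally the boundary of a Jordan domain. Approximate these Jordan domains from outside by analytic ones. By Rad\'o's theorem \cite{Po} we obtain a fixed finite number of windows in which both boundaries are as flat as we like, once $\eta'$ is small. So by Lemma~\ref{lem:window}, opening the layer along the wired side costs little in these windows. It costs little in the remaining discs by Lemma~\ref{lem:shield}(a). Closing the layer along $\ell$ only lowers $U$. Finally, $\Om_T^{\eta'}$ and $\Om^\eta$ are analytic and close to $\Om$, so Lemma~\ref{lem:holder} gives the claimed inequality.

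The opposite inequality follows by duality, and the assertion about $U$ is proved. For $f$, pass from $D_k$ to $D_k^\eta$ by two cuts. The first is a free cut along the free arc of $D_k^\eta$, linked to the wired arc of $D_k$ near $a$ and $b$. The intermediate domains are tame and their limit is close to $\Om$. So both cuts change $U$ little, and Lemma~\ref{lem:U} applies.
\end{proof}

\section{A Liouville theorem for martingales}\label{sec:liou}

Fix $\eps>0$ with $\sigma+\eps<1$ and $\sigma\lambda+\eps<\beta/2$. Run chordal $\mathrm{SLE}_\kappa$ from $a$ to $b$ in a marked domain $\Om$. Let $\Om_t$ be the slit domain at the moment when its conformal radius at $0$ is $re^{-t}$, and let $\zeta$ be the time at which $0$ is cut off from $b$. By the radial Loewner equation and \cite{ScW},
$$d\theta=\sqrt\kappa\,dB+\tfrac{\kappa-4}2\cot\tfrac\theta2\,dt,\qquad d\Theta=-\tfrac{\sqrt\kappa}2\,dB+\tfrac{8-\kappa}4\cot\tfrac\theta2\,dt,$$
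and $\zeta$ is the exit time of $\theta$ from $(0,2\pi)$.

\begin{prop}\label{prop:liou}
Let $\cM$ be a continuous function on marked domains, and put $w(r)=\max(1,r^{-\sigma-\eps})$. Suppose that:
\begin{enumerate}
\item $|\cM(\Om)|\lesssim w(r)$;
\item $|\cM(\Om)-\cM(\Om')|\lesssim\eta^\beta w(r)$ for pairs as in Lemma~\ref{lem:holder}, with $\theta_0=\pi/2$;
\item $\cM(\Om_t)\mathbf 1_{t<\zeta}$ is a martingale for every $\Om$;
\item replacing $(\psi,\Theta)$ by $(-\psi,\Theta+\pi)$ multiplies $\cM$ by $e^{-i\pi\sigma}$.
\end{enumerate}
Then $\cM(\Om)=c\,\Phi'(0)^\sigma$ for a constant $c$.
\end{prop}

\begin{proof}
Put $h(\theta)=\sin^\sigma(\theta/2)$. By It\^o's formula $e^{\lambda t}h(\theta_t)\mathbf 1_{t<\zeta}$ is a martingale. Under the measure $\tilde\PP$ tilted by it, $\zeta=\infty$ and
$$d\theta=\sqrt\kappa\,d\tilde B+2\cot\tfrac\theta2\,dt,\qquad d\Theta=-\tfrac{\sqrt\kappa}2\,d\tilde B .$$
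Let $m=\cM/h$. The standard bound $\PP(\zeta>1)\lesssim h(\theta)$, together with (1) and (3), gives $|m|\lesssim w(r)$. Also $e^{-\lambda t}m(\Om_t)$ is a $\tilde\PP$-martingale.

Let $\tau_n$ be the first time after $n$ at which $\theta=\pi$. The drift $2\cot(\theta/2)$ has derivative at most $-1$. Comparison with an Ornstein--Uhlenbeck process shows that $\tau_n$ has finite exponential moments of all orders less than $1$. Our martingale is $O(e^{(\sigma\lambda+\eps)t})$ and $\sigma\lambda+\eps<1$, so
\begin{equation}\label{eq:stop}
m(\Om)=\tilde\EE\big[e^{-\lambda\tau_n}m(\Om_{\tau_n})\big].
\end{equation}

\emph{Step 1: $m$ depends only on $r,\Theta,\theta$.} By scaling take $r=1$, with constants now depending on the original $r$. Then $\Om$ is the image of the marked unit disc with the same $\Theta$ and $\theta$ under a univalent map $\varphi(z)=z+O(z^2)$. Let $\psi$ now denote the map onto the slit disc at time $\tau_n$, and put $\rho=|\psi'(0)|=e^{-\tau_n}$. The map onto $\Om_{\tau_n}$ is $\varphi\circ\psi$. The distortion theorems for $\psi$ and for $1/\psi(1/\cdot)$ give
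$$|\psi(z)|\le\frac{\rho}{(1-|z|)^2},\qquad |\psi(z)|^2\le\frac{\rho\,|\psi'(z)|}{1-|z|^2}.$$
Let $\eta=C\sqrt\rho$ with $C$ large. For $|z|\le1-\eta$ we get
$$|\varphi(\psi(z))-\psi(z)|\lesssim|\psi(z)|^2\le\rho|\psi'(z)|/\eta .$$
By Koebe's quarter theorem, $\psi^{-1}\circ\varphi\circ\psi$ is defined there and moves points by at most $\eta/4$.

By continuity, (2) gives $|\cM(V)-\cM(V^\eta)|\lesssim\eta^\beta w$ for every marked domain $V$ with $\theta=\pi$. Apply this to both slit domains, and apply (2) to the images of $(1-\eta/2)\DD$ under $\psi$ and of $(1-\eta)\DD$ under $\varphi\circ\psi$. It follows that the values of $m$ on the two slit domains differ by $O(\rho^{\beta/2-\sigma-\eps})$. By \eqref{eq:stop}, its values on $\Om$ and on the disc differ by
$$O\big(\tilde\EE\, e^{(\sigma\lambda+\eps-\beta/2)\tau_n}\big),$$
which tends to $0$ as $n\to\infty$.

\emph{Step 2: $m$ does not depend on $\theta$.} Start from two values of $\theta$ and use the same $\tilde B$. The two processes $\Theta_t$ coincide, and $|\theta_t-\theta_t'|\le2\pi e^{-t}$. Stop both at the time $\tau_n$ of the first. By (2) and Step~1, the two initial values of $m$ differ by $O(\tilde\EE\, e^{(\sigma\lambda+\eps-\beta)\tau_n})$, which tends to $0$.

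\emph{Step 3.} With $r=e^{-t}$, we now have
$$m(t,\Theta)=e^{-\lambda s}\,\tilde\EE\, m\big(t+s,\Theta-\tfrac{\sqrt\kappa}2\tilde B_s\big).$$
By (4) the Fourier modes of $m$ are $e^{-i\nu\Theta}$ with $\nu\in\sigma+2\mathbb Z$. The coefficient of such a mode is therefore a constant times $e^{(\lambda+\kappa\nu^2/8)t}$. For $\nu=\sigma$ the exponent is $\sigma$. For $\nu\neq\sigma$ it is at least $\sigma+\frac\kappa2(1-\sigma)>1$, so the coefficient vanishes by the growth bound. Compare with \eqref{eq:phi}.
\end{proof}

\section{Passing to a limit}\label{sec:limit}

The size of $S(n)$ is not yet known, so we normalize by a regularized version of it:
$$\tilde S(n)=n^{-\sigma-\eps}\max\Big(1,\ \max_{1\le m\le n}m^{\sigma+\eps}S(m)\Big).$$
Then for all $m\ge1$,
\begin{equation}\label{eq:growth}
S(m)\le w(m/n)\,\tilde S(n).
\end{equation}
Call $n$ a \emph{record} if $S(n)=\tilde S(n)$. The sequence $n^{\sigma+\eps}\tilde S(n)$ is nondecreasing, and it increases only at records.

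\begin{prop}\label{prop:blow}
Every sequence $n_k\to\infty$ has a subsequence and a constant $c$ such that
$$f(D_k)/\tilde S(n_k)\to c\,\Phi'(0)^\sigma$$
for every tame sequence $D_k\to\Om$ of mesh $\delta_k\sim1/n_k$. If the $n_k$ are records, then $c\ne0$.
\end{prop}

\begin{proof}
By \eqref{eq:growth} the ratios are $O(w(r))$. Extract a subsequence along which they converge for approximations of a countable dense family of analytic domains. By Lemma~\ref{lem:holder} they then converge for all analytic domains. The limit extends by $\cM(\Om)=\lim_{\eta\to0}\cM(\Om^\eta)$ to a continuous function with properties (1) and (2). By Proposition~\ref{prop:tame} the ratios converge to $\cM(\Om)$ for every tame sequence. Property (4) is the symmetry of the lattice under a half turn.

If $\theta$ is near $0$ or $2\pi$, then by Theorem~B the interface is unlikely to reach a box of size comparable with $r$ around the origin. Hence
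\begin{equation}\label{eq:degen}
|f(D_k)|/\tilde S(n_k)\le o(1)\,w(r)\qquad\text{as }\theta(2\pi-\theta)\to0,
\end{equation}
uniformly in the domain. The same bound holds for $\cM$.

To prove (3), let $\Om$ be analytic and approximate it as in Theorem~A. Couple the interfaces so that they converge almost surely, together with their driving functions. Stop them at time $t$ or when $\theta$ leaves $(\theta_0,2\pi-\theta_0)$, whichever comes first. The slit domains are tame and converge to the stopped SLE domain. By the domain Markov property, $f(D_k)$ is the expectation of $f$ over the slit domains. Let $k\to\infty$ and then $\theta_0\to0$, using \eqref{eq:degen}. We get $\cM(\Om)=\EE[\cM(\Om_t);t<\zeta]$. By continuity this holds for all $\Om$, which gives (3). Proposition~\ref{prop:liou} now identifies $\cM$.

It remains to show that $c=0$ forces $S(n)=o(\tilde S(n))$ along $n=n_k$. Fix a configuration outside $\La_n$ and a small $\rho>0$. Call \emph{strands} the arcs of the loop configuration in $\La_n$ which join two ports of $\partial\La_n$. The variable $Y$ is a sum of contributions of strands. Given all the other strands, a strand $s$ is the interface of a Dobrushin domain. Its contribution is the variable $Y$ of that domain times a known factor of modulus $0$ or $1$.

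Let $m(s)\le\rho n$ be the largest integer such that no other strand meets $\La_{2m(s)}$, or $0$ if there is none. Reveal $s$ until it reaches $\La_{m(s)}$. At most two strands get that far, and the others contribute nothing. For one that does, the conditional expectation of its contribution has modulus at most $S(m(s))$, or at most $2$ if $m(s)=0$.

If $m(s)<\lfloor\rho n\rfloor$, then two strands meet $\La_{2m(s)+2}$. By Lemma~\ref{lem:four} and \eqref{eq:growth}, the total contribution of this case is
$$\lesssim\frac1n+\sum_{\text{dyadic }m\le\rho n}\frac mn\,S(m)\lesssim\big(\rho^{1-\sigma-\eps}+o(1)\big)\tilde S(n).$$

If $m(s)=\lfloor\rho n\rfloor$, the conditional expectation has modulus at most $|f(D_s)|$, where $D_s$ is the slit domain, lying between $\La_{m(s)}$ and $\La_n$. The numbers of crossings of annuli by strands are tight, uniformly in the outside configuration. So with probability as close to $1$ as we like, $D_s$ belongs to a fixed uniformly tame family. For $Z_k$ one takes $\partial\La_n$ together with the revealed diagonals and the last side crossed. By compactness, \eqref{eq:degen} and $c=0$, the ratio $f/\tilde S(n)$ tends to $0$ uniformly on such a family. Letting $\rho\to0$ finishes the proof.
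\end{proof}

Apply this to $f=F_h(0)-F_v(0)$. A quarter turn changes the sign of $f/\Phi'(0)^\sigma$, so $c=0$ for every subsequence. Hence there are only finitely many records, and $S(n)\lesssim n^{-\sigma-\eps}$. This is the second inequality of Proposition~\ref{prop:main}.

From now on $f=F(0)$, and $S$ refers to this observable. To find the normalization we work in the upper half-plane, with $\delta=1$ and with $a=0$ a port on the real axis. The other boundary ports are joined in consecutive pairs by forced arcs, which we call \emph{caps}. Let $F$ be any pointwise limit of observables of domains, possibly multi-sheeted, which coincide with this half-plane in growing neighborhoods of $a$. Here $\Phi'=2/(\pi z)$, and we take $\arg\Phi'=-\arg z$.

Along the subsequences of Proposition~\ref{prop:blow} we have
\begin{equation}\label{eq:half}
F(z_k)/\tilde S(n_k)\to c\,(2/\pi z)^\sigma\qquad\text{if }z_k/n_k\to z,\ \mathrm{Im}\,z>0 .
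\end{equation}
Indeed, for large $L$, opening all edges beyond distance $Ln_k$ leaves a tame domain. By Lemmas~\ref{lem:shield}(a) and~\ref{lem:U}, it changes $F(z_k)$ by $o_L(1)\tilde S(n_k)$.

Let $p(x)$ be the probability that $\gamma$ passes through the cap centered at $x$. The windings at its two ports are $\arg x\pm\pi/2$. So the values of $F$ there add up to $2\cos(\pi\sigma/2)e^{-i\sigma\arg x}p(x)$.

Let $G$ be smooth, with compact support in the closed half-plane minus $0$, and let $g(z)=R^{\sigma-1}G(z/R)$. Multiply \eqref{eq:cr} by $g(z)$ and sum by parts. Using $|F(e)|\le1$ to bound the Taylor remainders, we obtain
$$\sum_z\big(\partial_xg\,F_h+i\,\partial_yg\,F_v\big)+i\sum_{e\in\mathbb R}g(e)F(e)=O(R^{\sigma-2}).$$
The first summand equals $\bar\partial g\,F+\partial g\,(F_h-F_v)$. By the inequality just proved, the sum of the terms with $F_h-F_v$ is
$$\lesssim R^{\sigma-2}\cdot R\sum_{y\lesssim R}y^{-\sigma-\eps}\lesssim R^{-\eps}.$$
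Grouping the boundary ports into caps costs $O(R^{\sigma-1})=O(R^{-\eps})$. Therefore
\begin{equation}\label{eq:parts}
\sum_z\bar\partial g(z)\,F(z)+2i\cos\tfrac{\pi\sigma}2\sum_xg(x)\,e^{-i\sigma\arg x}p(x)=O(R^{-\eps}).
\end{equation}
Put $A(n)=n^\sigma\tilde S(n)$. We use \eqref{eq:parts} with two kinds of test function.

First let $G$ be nonnegative and not identically zero on the positive axis, and let it vanish on the negative axis. By Lemma~\ref{lem:arm} the second sum is at least $R^{-o(1)}$. By \eqref{eq:growth} the first is $O(A(R))$. Hence
\begin{equation}\label{eq:lower}
n^\eps A(n)\to\infty .
\end{equation}
Now divide \eqref{eq:parts} by $A(R)$ and let $R=n_k\to\infty$. By \eqref{eq:growth} and $\sigma+\eps<1$, dominated convergence applies to \eqref{eq:half}. By Green's formula, $i$ times the first sum tends to $\frac c2\int G(x)(2/\pi x)^\sigma dx$. The second sum is nonnegative, so $c\ge0$.

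Next let $\chi$ be a smooth function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and define
$$I(R)=-\mathrm{Re}\sum_zF(z)\,z^{\sigma-1}\,\bar\partial\big[\chi(|z|/R)\big].$$
Take $g=z^{\sigma-1}(\chi(|z|/R')-\chi(|z|/R))$ with $R\le R'\le2R$. Then $g(x)e^{-i\sigma\arg x}$ is real on both half-axes. The real part of \eqref{eq:parts} becomes
\begin{equation}\label{eq:cons}
I(R')-I(R)=O(R^{-\eps}).
\end{equation}
So $I(R)=I_\infty+O(R^{-\eps})$ for some $I_\infty$. On the other hand, \eqref{eq:half} and dominated convergence give
\begin{equation}\label{eq:Ic}
I(n_k)/A(n_k)\to(\pi/2)^{1-\sigma}c .
\end{equation}

By \eqref{eq:lower} there are infinitely many records. Along any subsequence of them $c\neq0$, so $A(n)\lesssim|I(n)|$ for all large records $n$. If $I_\infty$ were zero, this would contradict \eqref{eq:lower}. So $I_\infty\ne0$, and $A$ is bounded at records. It decreases between records, so it is bounded everywhere. This is the first inequality of Proposition~\ref{prop:main}.

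Finally, take any subsequence as in Proposition~\ref{prop:blow} along which $A(n_k)$ converges. By \eqref{eq:Ic},
$$c\,\lim A(n_k)=(2/\pi)^{1-\sigma}I_\infty=:c_q .$$
The right side does not depend on the subsequence. It is nonzero, hence positive because $c\ge0$. Thus $\delta_k^{-\sigma}F_k(0)\to c_q\Phi'(0)^\sigma$ for every tame sequence. Applying this to translates of $D_k$ gives uniform convergence on compact sets, and Theorem~\ref{thm:main} is proved for tame sequences. Note that $I_\infty$ is the same for every choice of the half-plane limit $F$, since $c_q$ is.

\section{Rough boundaries}\label{sec:rough}

A general domain cannot be approximated from outside in the plane, but it can be on a multi-sheeted surface. Proposition~\ref{prop:main} is local, and so gives us access to such surfaces.

By a \emph{polygon} we mean a compact simply connected surface glued from finitely many axis-parallel rectangles, without interior branch points. We count the marked points among its vertices. Its lattice approximations have straight rows of caps outside $o(1)$-neighborhoods of the vertices. We say that a sequence of domains is \emph{straight at $a$} if it coincides, up to a lattice rotation, with the half-plane of Section~\ref{sec:limit} in a fixed neighborhood of $a$. For such a sequence we consider the limit
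\begin{equation}\label{eq:bdry}
4\cos\tfrac{\pi\sigma}2\;\delta_k^{1-\sigma}\sum_xg(x)\,p_k(x)\to c_q\int g(x)\,|\Phi'(x)|^\sigma\,|dx| ,
\end{equation}
where $g\ge0$ is smooth and supported inside the straight part of the free arc.

\begin{lem}\label{lem:polygon}
For approximations of a polygon which are straight at $a$, \eqref{eq:bdry} holds.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:main}, $\delta_k^{-\sigma}F_k$ has weak subsequential limits $H$, with $|H|\lesssim d^{-\sigma}$, where $d$ is the distance to the boundary. The derivation of \eqref{eq:parts} is local, so it applies in the interior and along each side. It shows that $H$ is holomorphic. It also shows that on each side the boundary values of $H$ form a measure with the same argument as $(\Phi')^\sigma$.

Transfer $H/(\Phi')^\sigma$ to the strip. There it is bounded by a constant times the distance to the boundary to the power $-\sigma$. By repeated Schwarz reflection it extends to the plane, except possibly at the images of the vertices. Since $\sigma<1$, the mean value property shows that these singularities are removable and that the extension is bounded. So it is a constant $c'$.

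To find $c'$, form the sums $I_k(R)$ around $a$. They satisfy \eqref{eq:cons} up to $R=\rho/\delta_k$, for small fixed $\rho$. Thus $I_k(\rho/\delta_k)=I_k(R)+O(R^{-\eps})$. Let $k\to\infty$ along a subsequence, then $R\to\infty$ and $\rho\to0$. This gives $(\pi/2)^{1-\sigma}\mathrm{Re}\,c'=I_\infty$. As $c'$ is real, $c'=c_q$. Now \eqref{eq:bdry} follows from \eqref{eq:parts} and Green's formula.
\end{proof}

\begin{lem}\label{lem:sheets}
The limit \eqref{eq:bdry} holds for every planar sequence $D_k\to\Om$ which is straight at $a$.
\end{lem}

\begin{proof}
The number $p_k(x)$ is the probability that a vertex next to $x$ is connected to the wired arc, which is an increasing event. By mixing and Theorem~B, it is comparable to the probability of an open path from $x$ to a small fixed distance, under any outside conditions. So a cut away from the straight part which satisfies Lemma~\ref{lem:shield}(a), or its dual, multiplies $p_k(x)$ by $1+O(t)$. Call such a cut \emph{cheap} when $t$ is small. We prove the lower bound in \eqref{eq:bdry}. The upper bound is obtained by exchanging the colors in the construction.

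Take a rectilinear crosscut $\ell$ which starts on the straight free part, runs close to the free arc, and ends on the wired arc near $b$. Close all edges beyond $\ell$, which lowers $p_k$. Then open all edges outside a large disc, which is cheap. The limit $\Om'$ of the resulting domains is bounded and close to $\Om$.

Take a rectilinear Jordan domain $P\subset\Om'$, containing a large compact part of $\Om'$, whose boundary includes $\ell$ and the straight part near $a$. Join $\partial P$ by disjoint rectilinear paths to finitely many distinct points of the wired arc. These paths divide $\Om'\setminus P$ into bays. The $i$th bay is cut off by a rectilinear crosscut $c_i$, and the rest of its boundary is wired. Opening discs of radius $o(1)$ at the ends of the $c_i$ is cheap. After this, the $c_i$ cut off bays of the discrete domains as well.

Fix a square $\mathcal Q$ containing all these domains. A discrete bay is simply connected, so it lifts to the universal cover of $\mathcal Q\setminus c_i$. Opening the part of the bay that lies beyond $L$ turns of this cover is cheap for large $L$. Indeed, a dual path from $c_i$ to that part crosses a fixed quad of the plane in about $L$ different components of the bay, and the number of crossing clusters has a geometric tail.

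Replace each bay by the whole piece of the cover within $L$ turns, glued along $c_i$ and wired on the rest of its boundary. The result is a polygon $\Sigma$. The domain obtained after the cheap cuts is a wired cut of a lattice approximation of $\Sigma$. By monotonicity and Lemma~\ref{lem:polygon}, we get the lower bound in \eqref{eq:bdry} with $\Phi_\Sigma$ in place of $\Phi$, up to a factor close to $1$.

It remains to check that $\Phi'_\Sigma\to\Phi'_{\Om'}$ on the straight part. We let $P$ exhaust $\Om'$, and choose the ends of the $c_i$ increasingly dense among the prime ends. The uniformizing maps $\DD\to\Sigma$ have uniformly bounded projections to the plane. Along a subsequence these converge to a locally injective map, and the inverse maps converge on $\Om'$ to a univalent map $j:\Om'\to\DD$.

Suppose $j$ is not onto. Then the surfaces $\Sigma$ contain a fixed unbranched disc which continues a piece of $\Om'$ across $\partial\Om'$. This is impossible along $\ell$ and the straight part, which belong to $\partial\Sigma$. Elsewhere, such a disc eventually contains the final piece of some $c_i$, whose endpoint lies on $\partial\Sigma$. So $j$ is onto. The convergence on the straight part follows by reflection.
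\end{proof}

\begin{lem}\label{lem:sle}
For every planar sequence $D_k\to\Om$ which is straight at $a$, the conformal images of the interfaces converge to $\mathrm{SLE}_\kappa$.
\end{lem}

\begin{proof}
This is the usual martingale argument \cite{Sm06,KS}. Trace the interface from $b$, and map to the half-plane with $b\mapsto0$ and $a\mapsto\infty$. Take a subsequential limit, with driving function $V_t$ and Loewner maps $g_t$. Stop when $t$ or $|V_t|$ reaches a fixed level. The slit domains remain straight in a fixed neighborhood of $a$.

The conditional probabilities $p_k(x)$ are martingales, and Lemma~\ref{lem:sheets} applies to every convergent sequence of slit domains. Hence for all large $|x|$ on the free side,
$$\Big(\frac{x\,g_t'(x)}{g_t(x)-V_t}\Big)^\sigma=1+\frac{\sigma V_t}x+\frac{\sigma}{x^2}\Big(\frac{1+\sigma}2V_t^2-4t\Big)+O(|x|^{-3})$$
is a martingale up to the stopping time. So $V_t$ and $V_t^2-\kappa t$ are continuous local martingales, and L\'evy's theorem applies.
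\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Let $D_k\to\Om$ be arbitrary. We pass from $D_k$ to an approximation $D_k^\eta$ of $\Om^\eta$ by finitely many cuts, and show that their total effect on $U$ is small.

The cuts inside conformally small neighborhoods of $a$ and $b$ change $U$ little, by Theorem~B and Lemma~\ref{lem:shield}(a). Fix these neighborhoods. Cover the rest of the boundary by finitely many pockets $Q$, each cut off by a rectilinear crosscut $\Gamma$ and each with boundary of one color, say wired. It suffices to show that opening a layer $K$ along the middle part of this boundary changes $U$ by an amount that tends to $0$ with $\eta$.

Let $q>1$, and use Lemma~\ref{lem:shield}(b) with $N$ a conformal half-disc containing $K$. The event $E$ says that the interface of $Q$ avoids $N$. Move a marked point of $Q$ a short distance along the last segment of $\Gamma$. This is a cheap cut, and it makes $Q$ straight at that point. By Lemma~\ref{lem:sle}, for all but countably many sizes of $N$, the probabilities of $E$ before and after opening $K$ converge to SLE probabilities in two domains. These domains are close when $\eta$ is small, so the ratio in Lemma~\ref{lem:shield}(b) is close to $1$.

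For $q=1$ use Lemma~\ref{lem:shield}(c), as in \cite[Appendix A]{SS}. Explore from one side the successive crossings from $\Gamma$ to $K$. Their number is tight. By Theorem~B, each is joined to the wired arc on its unexplored side with probability tending to $1$ as $\eta\to0$.

Lemma~\ref{lem:U} and the bound $S(n)\lesssim n^{-\sigma}$ now give
$$\lim_{\eta\to0}\limsup_k\,\delta_k^{-\sigma}\,|f(D_k)-f(D_k^\eta)|=0 .$$
The sequence $D_k^\eta$ is tame, so the theorem holds at the origin. Translating as before, it holds uniformly on compact sets.
\end{proof}

\appendix
\section{A priori estimates}\label{sec:apriori}

The proof of the first lemma adapts the argument of van den Berg and Nolin \cite{BN} for percolation, which follows ideas of Kesten and Garban. Negative correlation takes the place of independence.

\begin{lem}\label{lem:four}
Under any boundary conditions on $\La_n$, the probability that two strands meet $\La_m$ is $O(m/n)$.
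\end{lem}

\begin{proof}
Each strand has a primal and a dual cluster of $\La_n$ along its sides. Two strands cannot share both, since each strand separates $\La_n$. By duality and mixing, it suffices to bound the probability, under the infinite-volume measure $\phi$, that two distinct clusters of $\La_{3R}$ join $\La_m$ to $\partial\La_{3R}$.

Let $Z$ count the clusters of $\La_{2R}$ which meet both $\La_R$ and $\partial\La_{2R}$. It has bounded second moment, and it decreases when edges of $\La_R$ are opened. Place about $(R/m)^2$ disjoint translates $B_i$ of $\La_{2m}$ in $\La_R$. Let $O_i$ be the event that $B_i$ contains an open circuit around its central copy of $\La_m$, and put
$$X_i=\frac{\mathbf 1_{O_i}}{\phi(O_i\mid\text{outside of }B_i)}-1 .$$
These variables are bounded, by Theorem~B. Given the outside of $B_i$, the variable $X_i$ has mean zero and is increasing, while $X_j$ is decreasing for $j\ne i$. By FKG, $\phi[X_iX_j]\le0$. So $\|\sum X_i\|_2\lesssim R/m$.

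Let $A_i$ be the event that two of the clusters counted by $Z$ meet the central box of $B_i$. Given the outside of $B_i$, couple the configuration with a larger one conditioned on $O_i$. On $A_i$ the circuit merges two of these clusters. Hence $\phi(A_i)\le-\phi[ZX_i]$, and
$$\sum_i\phi(A_i)\le\|Z\|_2\,\Big\|\sum_iX_i\Big\|_2\lesssim R/m .$$
So $\phi(A_i)\lesssim m/R$ for some $i$. This $A_i$ contains a translate of the event we had to bound.
\end{proof}

\begin{lem}\label{lem:arm}
In the half-plane of Section~\ref{sec:limit}, $p(x)\ge x^{-\sigma-o(1)}$ as $x\to+\infty$.
\end{lem}

\begin{proof}
The probability that $\mathrm{SLE}_\kappa$ comes within distance $\rho$ of a given boundary point is at least $c\rho^{8/\kappa-1}=c\rho^\sigma$; see \cite{AK}. If the discrete interface comes near a point of the free arc, an open path leads from there to the wired arc. Apply Theorem~A in a rectangle, and then mixing. We find that under free boundary conditions in the half-plane, an open path crosses the half-annulus of radii $r$ and $Lr$ with probability at least $cL^{-\sigma}$. This holds for all $r\ge r_0(L)$, with $c$ independent of $L$.

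Join such paths at successive overlapping scales by open half-circuits, using FKG and Theorem~B. A boundary vertex is then connected to distance $R$ with probability at least $R^{-\sigma-O(1/\log L)}$ for large $R$, and $L$ is arbitrary. By comparison of boundary conditions the same holds in the Dobrushin domain. One more half-circuit connects the path to the wired arc.
\end{proof}

\end{document}
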